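\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newcommand\R{\mathbb R}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Strong random orientations and the Tutte polynomial]
{Strong connectivity of random orientations and\\ approximation of the Tutte polynomial for $q\le1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a fully polynomial randomized approximation scheme for the probability that a random orientation of a given graph is strongly connected.

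More generally, we give such a scheme for the Tutte polynomial $T_M(x,y)$ of an arbitrary matroid at every rational point with $x,y\ge0$ and $q=(x-1)(y-1)\le1$. This was known for $x,y\ge1$. We also approximate every coefficient of $T_M(x,0)$. This covers the number of bases without broken circuits, the beta invariant, and the number of regions of a hyperplane arrangement.

The main lemma shows that a random walk on the maximal cones of a product of Bergman fans mixes rapidly. For $q\le0$ we give a second, elementary algorithm based on an exact recursion.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $G=(V,E)$ be a connected graph, and give each edge a direction by tossing a fair coin. Let $R(G)$ be the probability that every vertex can then be reached from every other vertex. We ask whether $R(G)$ can be estimated within a factor $1\pm\eps$ in time polynomial in $|E|$ and $1/\eps$. Direct simulation does not achieve this, since $R(G)$ is exponentially small already for cubic graphs.

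Call a set of vertices an \emph{inset} if no edge is directed out of it. Alm, Janson and Linusson \cite{AJL} study paths in random orientations by writing the absence of a path as a union of events, one for each possible inset. In their dense random graphs a few small cuts dominate, and the overlaps between the corresponding events are negligible. The same description applies here, but in a general graph all cuts must be kept. Uncrossing insets gives an exact recursion, and with it Las Vergnas' formula
\begin{equation}\label{LV}
R(G)=2^{-|E|}\,T_G(0,2).
\end{equation}
Here the Tutte polynomial of a matroid $M$ on $E$ with rank function $\operatorname{rk}$ is
\[
T_M(x,y)=\sum_{S\subseteq E}(x-1)^{\operatorname{rk}E-\operatorname{rk}S}(y-1)^{|S|-\operatorname{rk}S}.
\]
Our question is thus a case of the problem, raised by Welsh \cite{Welsh}, of approximating $T$ in the quadrant $x,y\ge0$.

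\medskip
In Theorem \ref{T:Tutte} we solve this problem, for all matroids, in the whole part of the quadrant where $q:=(x-1)(y-1)\le1$. Section \ref{S:Fans} states the results on polyhedral fans that we use. Section \ref{S:Lemmas} contains the mixing estimate, and Section \ref{S:Proofs} the algorithm. The mixing estimate resembles, in a geometric form, the bookkeeping of \cite{AJL}: a cone can be left through any of its walls, single walls give the main term, and places where two walls meet are discarded by a union bound.

In Section \ref{S:Rec} we return to insets and exact recursions. In Section \ref{S:Walk} the recursions lead to a second algorithm for $q\le0$, and in particular for $R(G)$. Its analysis is elementary and uses no fans.

\medskip
The earlier work is as follows. Exact evaluation of $T$ is \#P-hard at all but a few special points and one curve \cite{JVW}. For graphs there is an approximation scheme on the ferromagnetic Ising curve $q=2$ \cite{JS}, while for $x,y>1$ and $q>2$ approximation is as hard as for independent sets in bipartite graphs \cite{GJ}. There are schemes for dense graphs \cite{AFW} and for graphs with large minimum cut \cite{Karger}. Karger \cite{Karger} also approximates $1-R(G)$, using the dominance of small cuts, but this says nothing about $R(G)$ when it is small.

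The closest result is that of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}, who treat all matroids for $x,y\ge1$ and $q\le1$. Abdolazimi, Lindberg and Oveis Gharan \cite{ALO} discuss the open problem of approximating $T_M(1,0)$, the number of bases without broken circuits, and show that the natural extension of the walk in \cite{ALOV} can mix exponentially slowly. We know of no earlier scheme for general matroids at any point of the quadrant with $\min(x,y)<1$, apart from the origin. (Strong orientations of a graph can also be encoded as common bases of two matroids, so a scheme for counting common bases would give another route to the single case \eqref{LV}.) For recent inequalities between $T(0,2)$, $T(2,0)$ and $T(1,1)$, see \cite{Chen,FG}.

We rely on the Hodge theory of matroids \cite{AHK,ADH}. The beta invariant is described as the size of a fibre in \cite{AEP}. Reading an Alexandrov--Fenchel inequality as a spectral gap goes back to Hilbert, see \cite{SvH}, and Leake, Lindberg and Oveis Gharan \cite{LLO} relate such inequalities to walks on flags of flats. Section \ref{S:Walk} uses the discrete Bochner method, as in \cite{BCDP}.

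\section{Main Theorems}\label{S:Main}

Throughout, $M$ is a matroid of rank $r$ on a set $E$ of $n$ elements, given by an independence oracle. An \emph{FPRAS} for a quantity is a randomized algorithm which, with probability at least $3/4$, returns it within a factor $1\pm\eps$, in time polynomial in $n$ and $1/\eps$. The failure probability can be made exponentially small by taking medians.

\begin{theorem}\label{T:Tutte}
Let $x,y\ge0$ be fixed rational numbers with $(x-1)(y-1)\le1$. Then there is an FPRAS for $T_M(x,y)$.
\end{theorem}

In fact we can approximate single coefficients on the axes. Write
\[
T_M(x,0)=\sum_k b_k(M)\,x^k .
\]
The numbers $b_k=b_k(M)$ are nonnegative integers, and $b_1$ is the beta invariant.

\begin{theorem}\label{T:coef}
There is an FPRAS for $b_k(M)$, where $k$ is part of the input.
\end{theorem}

\begin{corollary}\label{C:appl}
Each of the following has an FPRAS:
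\begin{enumerate}
\item the probability $R(G)$, for an arbitrary connected graph $G$;
\item the absolute value of each coefficient of the characteristic polynomial of a matroid;
\item the number of regions, and the number of bounded regions, of a rational hyperplane arrangement in any dimension.
\end{enumerate}
\end{corollary}

A heuristic for Theorem \ref{T:coef} is the following. The number $b_k$ is the number of preimages of a generic point under a linear map from a fan onto $\R^d$. Let the point perform a Brownian motion, and follow one preimage, choosing at random when the fan branches. The Hodge index theorem says that this motion has no bottleneck. The difficulties are that the map collapses many cones, and that exponentially many cones may meet along a face. We handle the first by perturbing the metric. For the second we show that faces of codimension two can be ignored.

\section{Fans}\label{S:Fans}

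All vector spaces come with a lattice. A \emph{fan} is a rational polyhedral fan of pure dimension with balanced rational weights, considered up to subdivision. It is \emph{positive} if its weights are nonnegative. The whole space is regarded as a fan of weight $1$. A function is \emph{PL} if it is continuous, and linear with rational coefficients on the cones of some rational subdivision. A PL function on a fan extends to the whole space, where it is a difference of two convex PL functions.

Given an inner product, the \emph{mass} $m(\sigma)$ of a maximal cone is its weight times the covolume of the lattice in its span. If $u$ is linear on the cones of $X$, then the fan $uX$ consists of the cones $\tau$ of codimension one, with masses
\begin{equation}\label{div}
m(\tau)=\sum_{\sigma\supset\tau}m(\sigma)\,\partial_{\sigma/\tau}u .
\end{equation}
Here $\partial_{\sigma/\tau}$ is the derivative along the unit normal of $\tau$ pointing into $\sigma$. The resulting weights do not depend on the inner product. The weight of a fan of dimension zero is denoted by $\deg$.

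Let $N=\R^E/\R\mathbf 1$, and let $e_F\in N$ be the indicator vector of $F\subseteq E$. A \emph{flag} of a loopless matroid is a maximal chain of flats $\emptyset=F_0\subset F_1\subset\dots\subset F_r=E$. The \emph{Bergman fan} $\Sigma_M\subseteq N$ has for each flag a cone of weight $1$, generated by $e_{F_1},\dots,e_{F_{r-1}}$. These vectors are a lattice basis of their span. Let
\[
\alpha(\xi)=\frac1n\sum_{i\in E}\xi_i-\min_{i\in E}\xi_i ,\qquad \xi\in N.
\]
For $0\le j\le n-1$, let $Y_j$ be the union of the cones generated by $j$ of the vectors $e_i$, $i\in E$. It is the Bergman fan of the uniform matroid of rank $j+1$. We write $X\oplus X'$ for the push-forward of $X\times X'$ under addition.

\begin{fact}[see \cite{AHK,AR,FS,MS}]\label{F:trop}
\mbox{}
\begin{enumerate}
\item The product $u_1\cdots u_jX$ is symmetric and multilinear, and vanishes if some $u_i$ is linear. It is positive if $X$ is positive and all $u_i$ are convex.
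\item Push-forward by integer linear maps $\pi$ is functorial, preserves positivity, and satisfies $\pi_*((u\circ\pi)X)=u\,\pi_*X$.
\item Every positive fan of codimension one in $\R^d$ equals $\psi\R^d$ for a convex PL function $\psi$.
\item If $r\ge2$, then $\alpha\Sigma_M$ is the Bergman fan of the truncation of $M$ to rank $r-1$.
\item (Fan displacement rule.) If $X\subseteq N$ has dimension $n-1-j$, then
$X\oplus(-Y_j)=\deg(\alpha^{n-1-j}X)\,N$.
\end{enumerate}
\end{fact}

Let $X$ be positive of dimension $d$, and let $u_2,\dots,u_d$ be convex. By \eqref{div}, $\deg(u_1\cdots u_dX)$ is a nonnegative combination of values of $u_1$, so it is monotone in $u_1$. Hence $\deg$ extends continuously to all convex positively homogeneous functions, and the extension is still multilinear and monotone.

\begin{fact}[Hodge index theorem]\label{F:hodge}
Let $X$ be a product of Bergman fans, of dimension $d\ge2$, and let $h$ be convex and positively homogeneous. Then the quadratic form $u\mapsto\deg(u^2h^{d-2}X)$ is not positive definite on any two-dimensional space of PL functions.
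\end{fact}

For $h$ strictly convex on a simplicial subdivision of $X$ this is the Hodge--Riemann relation in degree one. It holds for Bergman fans by \cite{AHK}, and passes to products and subdivisions by \cite[Theorem 1.6 and Section 5]{ADH}. The general case follows by taking limits.

\begin{fact}\label{F:ADH}
Let $M$ be connected with $n\ge2$, let $M^*$ be its dual, and put
$W_k=(\alpha^{k-1}\Sigma_M)\oplus\Sigma_{M^*}$. Then
\[
\deg(\alpha^{n-1-k}W_k)=b_k(M),\qquad 1\le k\le r,
\]
and the sequence $b_1,\dots,b_r$ is positive and log-concave.
\end{fact}

The formula is \cite[Theorem 1.2]{ADH} combined with Fact \ref{F:trop}(ii); the classes $\gamma$ and $\delta$ there are the functions $\alpha(\xi)$ and $\alpha(\xi+\eta)$ on $\Sigma_M\times\Sigma_{M^*}$. Log-concavity is also proved in \cite{ADH}, and positivity is classical \cite{BO}.

\section{Two lemmas}\label{S:Lemmas}

In this section $X$ is a product of Bergman fans, of dimension $d\ge2$. Its \emph{facets} are the products of cones of flags, and its \emph{walls} are their faces of codimension one. Let $A$ be an inner product on the ambient space, with norm $|\cdot|_A$. For a facet $\sigma$, let $G_\sigma$ be the Gram matrix of its $d$ generators, and let $\theta_\sigma$ be the probability that a standard Gaussian vector in the span of $\sigma$ lies in $\sigma$. Define
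\[
w_A(\sigma)=\theta_\sigma\sqrt{\det G_\sigma},\qquad Z(A)=\sum_\sigma w_A(\sigma).
\]
We choose a random point $v\in X$ by picking $\sigma$ with probability $w_A(\sigma)/Z(A)$, and then a standard Gaussian vector in its span, conditioned to lie in $\sigma$. Gradients are taken inside the facets.

\begin{lemma}\label{L:Poincare}
There is a constant $c_d>0$, depending only on $d$, such that
\begin{equation}\label{degZ}
\deg(|\cdot|_A^d\,X)=c_dZ(A).
\end{equation}
Furthermore, if $F:X\to\R$ is bounded, continuous, and Lipschitz on each facet, then
\begin{equation}\label{gauss}
\Var F(v)\le2\E|\nabla F(v)|_A^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h=|\cdot|_A$ and write $v=\rho\omega$, where $\rho=|v|_A$. Then $\rho$ and $\omega$ are independent, and $\rho$ has density proportional to $\rho^{d-1}e^{-\rho^2/2}$. Let $\nabla_S$ be the gradient on the unit sphere. We first show that, for every PL function $u$,
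\begin{equation}\label{crofton}
\deg(u^2h^{d-2}X)=c_dZ(A)\,B(u),\qquad
B(u):=\E\Bigl(u(\omega)^2-\frac{|\nabla_Su(\omega)|_A^2}{d-1}\Bigr).
\end{equation}

Consider first any two-dimensional fan $Y$, subdivided so that $u$ is linear on its cones. It meets the unit sphere in a union of arcs, and $u''=-u$ on each arc. By \eqref{div} and integration by parts,
\begin{equation}\label{arcs}
\deg(u^2Y)=\sum_{\text{arcs }\gamma}m(\gamma)\int_\gamma\bigl(u^2-(u')^2\bigr).
\end{equation}

The norm $h$ is a constant multiple of $\E|g|$, where $g$ is a standard Gaussian linear functional. By multilinearity and continuity, the left-hand side of \eqref{crofton} is therefore a constant multiple of $\E\deg(u^2Y)$, where $Y=|g_1|\cdots|g_{d-2}|X$ and the $g_i$ are independent copies of $g$. For generic $g_i$, \eqref{div} shows that $Y$ is the section of $X$ by their common kernel. Its part in $\sigma$ has mass $2^{d-2}J_\sigma\sqrt{\det G_\sigma}$, where $J_\sigma$ is the volume spanned by the restrictions of the $g_i$ to the span of $\sigma$. (We use this for rational $g_i$; the formula \eqref{arcs} then holds for all generic $g_i$ by continuity.)

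In the span of $\sigma$, the common kernel is a uniformly random plane, independent of $J_\sigma$, and $\E J_\sigma$ depends only on $d$. A uniform point on the unit circle of this plane is uniform on the sphere, and the tangent of the circle is uniform in the $(d-1)$-dimensional tangent space. Taking expectations in \eqref{arcs} thus gives \eqref{crofton}.

If convex PL functions $u$ tend to $h$, then their gradients on each facet converge boundedly almost everywhere. This gives \eqref{degZ}.

By Fact \ref{F:hodge}, $B$ is not positive definite on any two-dimensional space of PL functions. The same holds on the closure of these functions in the norm $(\E u^2+\E|\nabla_Su|_A^2)^{1/2}$. This closure contains every function on the unit sphere of $X$ that is continuous, and Lipschitz on each facet. Indeed, extend such a function homogeneously, and interpolate it on finer and finer edgewise subdivisions of the simplicial fan $X$. The interpolants converge uniformly and have bounded gradients, so they converge weakly; and the weak and strong closures of a linear space agree.

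Now $B(1)>0$, and every function with mean zero is $B$-orthogonal to $1$. Hence, for all such Lipschitz functions $u$,
\begin{equation}\label{sphere}
\Var u(\omega)\le\frac1{d-1}\E|\nabla_Su(\omega)|_A^2 .
\end{equation}

Finally, $\Var F=\E\Var(F\mid\omega)+\Var\E(F\mid\omega)$. The logarithm of the density of $\rho$ has second derivative at most $-1$. By the Brascamp--Lieb inequality, the first term is thus at most $\E(\partial_\rho F)^2$. By \eqref{sphere} and the Cauchy--Schwarz inequality, the second term is at most $\frac{\E\rho^2}{d-1}\E|\nabla^\perp F|_A^2$, where $\nabla^\perp F$ is the component of the gradient orthogonal to $v$. Since $\E\rho^2=d\le2(d-1)$, this proves \eqref{gauss}.
\end{proof}

The \emph{wall walk} moves from a facet $\sigma$ by choosing one of its $d$ walls uniformly, and then choosing a facet containing that wall with probability proportional to $w_A$. It is reversible with stationary distribution $w_A/Z(A)$. Its eigenvalues are nonnegative, since its two half steps are adjoint to each other.

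\begin{lemma}\label{L:gap}
Suppose that the eigenvalues of all the matrices $G_\sigma$ lie in an interval $[\lambda,\Lambda\lambda]$. Then the wall walk has spectral gap at least $(2\cdot10^4\Lambda^2d^7)^{-1}$.
\end{lemma}

\begin{proof}
By scaling $A$ we may assume that $\lambda=1$. Condition on the facet $\sigma$, and let $t=(t_1,\dots,t_d)$ be the coordinates of $v$ with respect to its generators. Then $t$ has density proportional to $p(t)=e^{-t^{T}Gt/2}$ on $t\ge0$, where $G=G_\sigma$. We have $|(Gt)_i|\le\sqrt\Lambda\,\rho$ and $|G_{ij}|\le\Lambda$.

Write $p$ as the integral of $-\partial_ip$ over larger values of $t_i$, or of $\partial_i\partial_jp$ over larger values of $t_i$ and $t_j$. It follows that the density of $t_i$ is at most $\E|(Gt)_i|\le\sqrt{\Lambda d}$, and that for $i\ne j$ the joint density of $(t_i,t_j)$ is at most
\[
\E|(Gt)_i(Gt)_j-G_{ij}|\le\Lambda(d+1).
\]
Put $K=\Lambda d^2(d+1)$, $\delta=1/(16\sqrt K)$ and $L=32K$, and let $s$ be the second smallest coordinate of $t$. Union bounds over single walls and over pairs of walls show that $\min_it_i$ has density at most $\sqrt K$, and that $s$ has density at most $Ks$. Hence
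\begin{equation}\label{walls}
\P(\min_it_i<\delta\mid\sigma)\le\frac1{16},\qquad
\E\bigl(s^{-2}\mathbf 1\{\delta e^{-L}<s<\delta\}\mid\sigma\bigr)\le KL .
\end{equation}

Let $f$ be a function on the facets with mean zero. Let $f_i(\sigma)$ be the $w_A$-weighted average of $f$ over the facets containing the wall $t_i=0$ of $\sigma$, and let $g=\max_i|f-f_i|$. The Dirichlet form of the walk is
\[
\frac1d\E\sum_i(f-f_i)^2\ge\frac1d\|g\|^2,
\]
where $\|\cdot\|$ is the $L^2$ norm.

We extend $f$ to a function on $X$. Let $\chi(s)$ be $0$ for $s\le\delta e^{-L}$, $1$ for $s\ge\delta$, and linear in $\log s$ in between. At a point of $\sigma$ whose smallest coordinate is $t_i$, put
\[
F=\chi(s)\bigl(f+\eta\,(f_i-f)\bigr),\qquad \eta=\Bigl(1-\frac{t_i}{\min(s,\delta)}\Bigr)_+ .
\]
If the smallest coordinate is not unique, then $\eta=0$ or $\chi=0$. On a wall, $F=\chi(s)f_i$, which does not depend on the facet used. Near the faces of codimension two, $F=0$. Thus $F$ is continuous on $X$ and Lipschitz on each facet.

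We have $|F-f|\le|f|+g$, and $F=f$ when $\min_it_i\ge\delta$. By \eqref{walls},
\[
\|F-f\|\le\tfrac14(\|f\|+\|g\|).
\]
Since $G\ge I$, the length of a gradient is at most its Euclidean length in the coordinates $t$. Further, $\chi'=1/(Ls)$ where it is not zero, and $|\nabla\eta|^2\le2/\min(s,\delta)^2$. So \eqref{walls} gives
\begin{align*}
\|\nabla F\|&\le(K/L)^{1/2}(\|f\|+\|g\|)+(2KL+2\delta^{-2})^{1/2}\|g\|\\
&\le32^{-1/2}(\|f\|+\|g\|)+24K\|g\| .
\end{align*}
By Lemma \ref{L:Poincare},
\[
\|f\|\le\|F-f\|+\sqrt2\,\|\nabla F\|\le\tfrac12(\|f\|+\|g\|)+34K\|g\|.
\]
Hence $\|f\|\le69K\|g\|$, and the gap is at least $(69^2K^2d)^{-1}$. The result follows since $K\le2\Lambda d^3$.
\end{proof}

\section{Proofs}\label{S:Proofs}

We first show that $Z(A)$ is close to the degree of a linear map when $A$ is close to the pull-back of the Euclidean norm $|\cdot|$ on $\R^d$.

\begin{lemma}\label{L:proj}
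Let $X$ be as in Section \ref{S:Lemmas}, let $\pi$ be an integer linear map to $\R^d$, and let $\kappa$ and $\psi$ be convex PL functions. Suppose that
\[
\pi_*X=D\,\R^d,\qquad \pi_*(\kappa X)=\psi\R^d,\qquad \psi\le CD|\cdot|,
\]
where $C,D>0$. If $a\ge0$ and $|\pi v|\le|v|_A\le|\pi v|+a\kappa(v)$ for all $v$, then
\[
D\le Z(A)\le D(1+Ca)^d .
\]
\end{lemma}

\begin{proof}
Let $h(v)=|\pi v|$ and $\varphi(z)=\deg((h+z\kappa)^dX)$ for $z\ge0$. The line $\R$ is a Bergman fan, so \eqref{degZ} gives $\deg(|\cdot|^d\,\R^d)=c_d$. By Fact \ref{F:trop}(ii) and monotonicity,
\[
\varphi(0)=c_dD,\qquad \varphi'(0)=d\deg(\psi\,|\cdot|^{d-1}\R^d)\le dC\varphi(0).
\]
With $\ell=h+z\kappa$, Fact \ref{F:hodge} and continuity give
\[
\deg(\kappa^2\ell^{d-2}X)\deg(\ell^dX)\le\deg(\kappa\ell^{d-1}X)^2 .
\]
This says that $\varphi^{1/d}$ is concave, so $\varphi(a)\le\varphi(0)(1+Ca)^d$. Finally, $\varphi(0)\le c_dZ(A)\le\varphi(a)$ by \eqref{degZ} and monotonicity.
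\end{proof}

The next lemma is a weak form of an inequality of Swartz \cite{Swartz}. We include a proof.

\begin{lemma}\label{L:ratio}
If $M$ is connected and $n\ge2$, then $b_{k+1}\le nb_k$ for $1\le k\le r$.
\end{lemma}

\begin{proof}
By log-concavity it suffices to prove $b_2\le(n-2)b_1$. This is clear for $n=2$. For $n\ge3$ and $e\in E$ we have $b_k(M)=b_k(M\setminus e)+b_k(M/e)$, and by a theorem of Tutte at most one of the two minors is disconnected. By induction, the connected ones contribute at most $(n-3)b_1(M)$ to $b_2(M)$.

A minor that is a direct sum of nonempty matroids $N_1$ and $N_2$ contributes $b_1(N_1)b_1(N_2)$. In this case $M$ is a series or parallel connection at $e$ of connected matroids $M_1,M_2$, where $N_i$ is $M_i\setminus e$ or $M_i/e$, and $b_1(M)=b_1(M_1)b_1(M_2)$; see \cite{Bry}. Since $b_1(N_i)\le b_1(M_i)$, the contribution is at most $b_1(M)$.
\end{proof}

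\begin{proof}[Proof of Theorem \ref{T:coef}]
The polynomial $T_M(x,0)$ is the product of the polynomials of the components of $M$, and all coefficients are nonnegative. We may therefore assume that $M$ is connected, $n\ge3$ and $1\le k\le r$. Let $d=n-1$ and
\[
X=(\alpha^{k-1}\Sigma_M)\times\Sigma_{M^*}\times Y_k\subseteq N^3 .
\]
This is a product of the Bergman fans of three loopless matroids $M_1,M_2,M_3$, and its dimension is $(r-k)+(n-r-1)+k=d$. We write its points as $v=(\xi,\eta,\zeta)$. We identify $N$ with $\R^d$ by putting one fixed coordinate equal to zero. Then
\begin{equation}\label{norms}
\max_i\xi_i-\min_i\xi_i\le2|\xi|,\qquad |\xi|\le n^2\alpha(\xi).
\end{equation}
We use two maps from $X$ to $\R^d$, of degrees $b_k$ and $1$.

The first is $\pi_1(v)=\xi+\eta-\zeta$. By Facts \ref{F:trop}(v) and \ref{F:ADH},
\[
\pi_{1*}X=W_k\oplus(-Y_k)=b_kN .
\]
Let $\kappa_1(v)=\alpha(\xi)+\alpha(\zeta)$. By Fact \ref{F:trop}(iii) there is a convex $\psi_1$ with
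\[
\psi_1N=\pi_{1*}(\kappa_1X)=W_{k+1}\oplus(-Y_k)+W_k\oplus(-Y_{k-1}),
\]
where the first term is absent if $k=r$. After subtracting a linear function we have $\psi_1\ge0$. Apply $\oplus(-Y_1)$ to both sides, and note that $Y_{j-1}\oplus Y_1=jY_j$. Fact \ref{F:trop}(v) and Lemma \ref{L:ratio} yield
\[
\sum_{i\in E}\psi_1(e_i)=\deg(\psi_1\alpha^{d-1}N)=(k+1)b_{k+1}+kb_k\le2n^2b_k .
\]
Since $\xi=\sum_i(\xi_i-\min\xi)e_i$, convexity and \eqref{norms} give $\psi_1\le4n^2b_k|\cdot|$.

For the second map, choose a basis $B_j$ of each $M_j$, and let $\pi_0$ restrict the $j$th component of $v$ to $B_j$. We identify $\prod_j\R^{B_j}/\R\mathbf 1$ with $\R^d$ by again putting one coordinate in each factor equal to zero. Restriction to a spanning set $B$ pushes the Bergman fan of a matroid forward to that of its restriction to $B$. Indeed, each flag of the restriction comes from exactly one flag, namely its closure, and all other cones lose dimension. Applying this to the $M_j$ and their truncations, we get
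\[
\pi_{0*}X=\R^d,\qquad \pi_{0*}(\kappa_0X)=\psi_0\R^d .
\]
Here $\kappa_0(v)=\alpha(\xi)+\alpha(\eta)+\alpha(\zeta)$, and $\psi_0$ is the corresponding sum for the sets $B_j$. By \eqref{norms}, $\psi_0\le4|\cdot|$.

Put $a=\eps/(40n^5)$ and $Q(v)=|\xi|^2+|\eta|^2+|\zeta|^2$, and define inner products by
\[
|v|_{A_0}^2=|\pi_0v|^2+a^2Q(v),\qquad
|v|_{A_1}^2=|\pi_1v|^2+a^2(|\xi|^2+|\zeta|^2).
\]
By \eqref{norms}, $|v|_{A_j}\le|\pi_jv|+an^2\kappa_j(v)$. Lemma \ref{L:proj} thus gives
\begin{equation}\label{ends}
1\le Z(A_0)\le e^{\eps/10},\qquad b_k\le Z(A_1)\le e^{\eps/10}b_k .
\end{equation}

It remains to estimate $Z(A_1)/Z(A_0)$. Below, ``polynomial'' means polynomial in $n$ and $1/\eps$. Since $\eta=\pi_1v-\xi+\zeta$, every $A$ on the segment from $A_0$ to $A_1$ satisfies
\begin{equation}\label{cond}
\tfrac14a^2Q(v)\le|v|_A^2\le n^{O(1)}Q(v).
\end{equation}
On the span of a facet, each coordinate $t_i$ is a difference of two entries of $\xi$, $\eta$ or $\zeta$. Hence $|t|^2/(4n)\le Q(v)\le n^2|t|^2$, and Lemma \ref{L:gap} applies with a polynomial $\Lambda$. Up to a factor depending only on $d$,
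\begin{equation}\label{vol}
w_A(\sigma)=\det G_\sigma\cdot\operatorname{vol}\{t\ge0:t^{T}G_\sigma t\le1\}.
\end{equation}
So two weights differ by a factor of at most $\Lambda^{3d/2}$. There are at most $n^d$ facets. Consequently the wall walk comes within total variation distance $\eps'$ of stationarity in a polynomial times $\log(1/\eps')$ steps, from any starting facet.

By \eqref{cond}, we can divide the segment into a polynomial number $\ell$ of pieces such that the quadratic forms $A,A'$ at the ends of each piece are within a factor $1+1/(10d)$ of each other. By \eqref{vol}, $w_{A'}/w_A$ then lies in $[1/2,2]$. Its mean under $w_A/Z(A)$ is $Z(A')/Z(A)$. By Chebyshev's inequality, $O(\ell^3\eps^{-2})$ samples give this ratio within a factor $1\pm\eps/(10\ell)$, except with probability $1/(10\ell)$. We return the product of the $\ell$ estimates, which approximates $b_k$ by \eqref{ends}.

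Finally we implement the steps. A wall is obtained by omitting one flat from one of the three flags. It lies in at most $n$ facets, which can be listed with the oracle. The weights \eqref{vol} are determinants times volumes of explicit convex bodies, so they have an FPRAS \cite{DFK}. We need a polynomial number of them. We take the relative error and failure probability of each to be a sufficiently small inverse polynomial. Then the simulated walks can be coupled to agree with the exact ones with probability at least $0.99$, and the product changes by a factor of at most $1\pm\eps/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Tutte}]
The case $x,y\ge1$ is proved in \cite{ALOV}. The case $y=0$ follows from Theorem \ref{T:coef}, and so does $x=0$, because $T_M(x,y)=T_{M^*}(y,x)$. By the same duality we may assume that $x>0$ and $0<y<1$. We reduce this case to the point $(x_0,0)$, where
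\[
x_0=1-q=y+x(1-y)>y .
\]

Let $\ell$ be a large integer and $j=\lfloor\ell y/x_0\rfloor$. Let $U$ be the uniform matroid of rank $j$ on $\ell+1$ elements, one of which is called $p$. In Brylawski's tensor product $M\otimes U$, each $e\in E$ is replaced by $\ell$ elements. A set containing $s_e$ of these for each $e$ has rank
\[
\sum_e\min(s_e,j-1)+\operatorname{rk}\{e:s_e\ge j\},
\]
so we have an oracle for $M\otimes U$. Put
\[
c=T_U(x_0,0)/x_0,\qquad y'=T_{U/p}(x_0,0)/c,\qquad x'=1+q/(y'-1).
\]
The tensor product formula (see \cite{BO,JVW}) reads
\begin{equation}\label{tensor}
T_{M\otimes U}(x_0,0)=c^n(1-y')^r\,T_M(x',y').
\end{equation}

With $c_i=\binom{\ell-i}{j-i}x_0^i$ we have
\[
T_U(x_0,0)=\sum_{i=1}^jc_i,\qquad T_{U/p}(x_0,0)=\sum_{i=1}^jc_i\frac{j-i}{\ell-i}.
\]
Here $c_{i+1}/c_i\le x_0j/\ell\le y<1$, and $0\le\frac j\ell-\frac{j-i}{\ell-i}\le\frac i\ell$. Hence $y'=y+O(1/\ell)$ and $x'=x+O(1/\ell)$, with constants depending only on $x$ and $y$. The polynomial $T_M$ has nonnegative coefficients and degree at most $n$, so
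\[
T_M(x',y')=e^{O(n/\ell)}\,T_M(x,y).
\]
We take $\ell$ to be a large multiple of $n/\eps$, and approximate the left-hand side of \eqref{tensor}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:appl}]
Part (i) follows from \eqref{LV}, which is derived in the next section. The numbers in (ii) are the coefficients of $T_M(1+z,0)$, and thus nonnegative combinations of the $b_k$. For (iii), let $M$ be the matroid of the arrangement together with the hyperplane at infinity. By Zaslavsky's theorem (see \cite{BO}), there are $\frac12T_M(2,0)$ regions. Of these, $b_1(M)$ are bounded if the normals span the space, and none otherwise.
\end{proof}

\section{Exact recursions}\label{S:Rec}

The recursions in this section are classical, see \cite{BO}. We derive the first from the insets of \cite{AJL}. Let $s(G)=2^{|E|}R(G)$ be the number of strongly connected orientations, where a loop has two orientations.

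\begin{lemma}\label{L:inset}
Let $e$ be an edge of a connected graph $G$. Then $s(G)=2s(G\setminus e)$ if $e$ is a loop, $s(G)=0$ if $e$ is a bridge, and $s(G)=s(G\setminus e)+s(G/e)$ otherwise. Hence $s(G)=T_G(0,2)$.
\end{lemma}

\begin{proof}
Call an inset proper if it is neither $\emptyset$ nor $V$. An orientation is strongly connected if and only if it has no proper inset. The first two cases are clear.

In the third case, let $e=uv$ and fix an orientation of $G\setminus e$. If it has no proper inset, it contributes $2$ to both sides. If some proper inset contains both or neither of $u$ and $v$, it contributes $0$ to both sides.

Otherwise every proper inset separates $u$ from $v$. Suppose that $S\ni u$ and $S'\ni v$ are two of them. Then $S\cap S'$ and $S\cup S'$ are insets that do not separate $u$ from $v$, so $S'=V\setminus S$. This is impossible, since $G\setminus e$ is connected. Hence all proper insets contain the same end of $e$. Exactly one direction of $e$ destroys them all, and the contribution is $1$ to both sides.
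\end{proof}

Thus $s(G)=T_M(2,0)$, where $M$ is the matroid whose circuits are the minimal cuts of $G$. For a flag of a loopless matroid $M$, write $n_i=|F_i|-|F_{i-1}|$. Let $M^{(j)}$ be the truncation of $M$ to rank $j$.

\begin{lemma}\label{L:flags}
If $M$ is loopless and $r\ge1$, then
\begin{enumerate}
\item $\displaystyle T_M(1,0)=\sum_{\text{flags}}\ \prod_{i=1}^r\frac{n_i}{|F_i|}$, and
\item $\displaystyle T_M(x,0)=x\sum_{j=1}^r(x-1)^{r-j}\,T_{M^{(j)}}(1,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu_F$ be the absolute value of the M\"obius function at the flat $F$, so that $T_M(x,0)=\sum_F\mu_F(x-1)^{r-\operatorname{rk}F}$. By Weisner's theorem, for each $e\in F$ we have $\mu_F=\sum\mu_H$, summed over the flats $H\not\ni e$ covered by $F$. Averaging over $e$ gives
\[
\mu_F=\sum_{H\text{ covered by }F}\frac{|F|-|H|}{|F|}\,\mu_H ,
\]
and (i) follows by iteration.

Let $m_j$ be the sum of $\mu_F$ over the flats of rank $j$. The defining recursion of the M\"obius function gives $T_{M^{(j)}}(1,0)=m_{j-1}-m_{j-2}+\dots\pm m_0$. Writing the factor $x$ as $(x-1)+1$, we obtain (ii).
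\end{proof}

\section{An elementary walk for $q\le0$}\label{S:Walk}

Let $M$ be loopless with $r\ge2$. We perturb the weights in Lemma \ref{L:flags}(i) slightly. For a flag, let $z_i=|F_i|-|F_i|^2/n^2$, and let $\nu$ be the distribution on flags proportional to
\[
\prod_{i=1}^rn_i\Big/\prod_{i=1}^{r-1}z_i .
\]
The walk chooses $i\in\{1,\dots,r-1\}$ uniformly. With probability $z_i/(n\,n_in_{i+1})$ it replaces $F_i$ by a uniformly random flat strictly between $F_{i-1}$ and $F_{i+1}$, and otherwise it stays.

\begin{theorem}\label{T:walk}
This walk is reversible with respect to $\nu$, has nonnegative eigenvalues, and has spectral gap at least $1/(n^3r)$. The same holds for the walk on the remaining flats if $F_1,\dots,F_j$ are kept fixed.
\end{theorem}

\begin{proof}
For a function $f$ on flags, let $g_i$ be $f$ minus its uniform average over the choices of $F_i$. Put $L_if=z_ig_i/(n_in_{i+1})$ and $L=\sum_iL_i$. The transition matrix is $I-L/(n(r-1))$. The product $\nu z_i/(n_in_{i+1})$ does not depend on $F_i$. Hence $L_i$ is self-adjoint in $L^2(\nu)$, with
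\[
\langle f,L_if\rangle=\E\frac{z_ig_i^2}{n_in_{i+1}},
\]
and $0\le L_i\le n$. Any two flags of a geometric lattice are connected by changes of single flats, so the walk is irreducible. It therefore suffices to prove that $\|Lf\|^2\ge n^{-2}\langle f,Lf\rangle$.

If $|i-j|\ge2$, then $L_i$ and $L_j$ commute, so $\langle L_if,L_jf\rangle\ge0$. Define
\[
\theta_i^+=\frac{n_iz_{i+1}}{(n_i+n_{i+1})z_i},\qquad
\theta_i^-=\frac{n_{i+1}z_{i-1}}{(n_i+n_{i+1})z_i}.
\]
These are nonnegative, and $1-\theta_i^+-\theta_i^-=n^{-2}n_in_{i+1}/z_i$. We claim that
\begin{equation}\label{adj}
2\langle L_if,L_{i+1}f\rangle\ge-\E\theta_i^+(L_if)^2-\E\theta_{i+1}^-(L_{i+1}f)^2 .
\end{equation}
Summing over $i$, we then get
\[
\|Lf\|^2\ge\sum_i\E(1-\theta_i^+-\theta_i^-)(L_if)^2=n^{-2}\langle f,Lf\rangle .
\]

To prove \eqref{adj}, fix all flats except $P=F_i$ and $H=F_{i+1}$. These are an incident point and line in a geometry of rank three. Write $(a,b,c)=(n_i,n_{i+1},n_{i+2})$; the sum $m=a+b+c$ is fixed. We have $g:=g_i=f-\psi(H)$ and $h:=g_{i+1}=f-\phi(P)$, where $\psi$ and $\phi$ are the two averages. After adding a constant to $f$ we may assume that $\sum_P\phi(P)=0$. Since $\nu$ is proportional to $abc/(z_iz_{i+1})$, we have to show that
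\[
\sum_{P\subset H}S\ge0,\qquad\text{where}\quad
S=\frac1b\Bigl(2gh+\frac{c\,g^2}{a+b}+\frac{a\,h^2}{b+c}\Bigr).
\]
Completing the square in $f$ gives
\begin{multline*}
S-\frac{2\psi g}{a+b}-\frac{2\phi h}{b+c}
=\frac{m(m+b)}{b(a+b)(b+c)}\Bigl(f-\frac{(a+b)\phi+(b+c)\psi}{m}\Bigr)^2\\
+\frac1m\Bigl(\frac{a\,\psi^2}{a+b}+\frac{c\,\phi^2}{b+c}-2\phi\psi\Bigr).
\end{multline*}
The two terms subtracted on the left sum to zero over all pairs $P\subset H$, because $a+b$ depends only on $H$ and $b+c$ only on $P$. The flats covering a given flat partition the elements outside it. Thus $\sum_{P}a/(a+b)=1$ for each $H$, and $\sum_Hc/(b+c)=d_P-1$ for each $P$, where $d_P$ is the number of lines through $P$. Since two points lie on exactly one line,
\begin{align*}
m\sum_{P\subset H}S&\ge\sum_H\psi(H)^2+\sum_P(d_P-1)\phi(P)^2-2\sum_{P\subset H}\phi(P)\psi(H)\\
&=\sum_H\Bigl(\psi(H)-\sum_{P\subset H}\phi(P)\Bigr)^2-\Bigl(\sum_P\phi(P)\Bigr)^2\ge0 .
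\end{align*}
This proves \eqref{adj}. If $F_1,\dots,F_j$ are fixed, we use the same argument for the indices $i>j$.
\end{proof}

Theorem \ref{T:walk} gives a second FPRAS for $T_M(1,0)$. Given $F_1,\dots,F_j$, there are at most $n$ choices of $F_{j+1}$. By sampling we find one whose conditional probability is at least $1/(2n)$, and estimate that probability. The product of these estimates approximates the probability of one flag, and hence gives the normalizing constant of $\nu$. By Lemma \ref{L:flags}(i), it remains to divide by $n$ and multiply by the mean of $\prod_{i<r}z_i/|F_i|$, a variable with values in $[1/e,1]$.

Lemma \ref{L:flags}(ii) now gives $T_M(x,0)$ for $x\ge1$, and in particular $R(G)$. By \eqref{tensor} and duality we obtain all points of the quadrant with $q\le0$ and $\min(x,y)<1$. For $x<1$ the terms in Lemma \ref{L:flags}(ii) alternate in sign, which is why we needed fans for the unit square.

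\begin{problem}
Is there an equally simple walk for the beta invariant?
\end{problem}

\begin{problem}
Is there an FPRAS for the probability of strong connectivity if, as in the annealed model of \cite{AJL}, each edge of a given graph is first kept with probability $p<1$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ALO} D. Abdolazimi, K. Lindberg and S. Oveis Gharan, On optimization and counting of non-broken bases of matroids, \emph{APPROX/RANDOM} 2023.

\bibitem{AHK} K. Adiprasito, J. Huh and E. Katz, Hodge theory for combinatorial geometries, \emph{Ann. of Math.} 188 (2018).

\bibitem{AR} L. Allermann and J. Rau, First steps in tropical intersection theory, \emph{Math. Z.} 264 (2010).

\bibitem{AJL} S. E. Alm, S. Janson and S. Linusson, Correlations for paths in random orientations of $G(n,p)$ and $G(n,m)$, \emph{Random Structures Algorithms} 39 (2011).

\bibitem{AFW} N. Alon, A. Frieze and D. Welsh, Polynomial time randomized approximation schemes for Tutte--Gr\"othendieck invariants: the dense case, \emph{Random Structures Algorithms} 6 (1995).

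\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant, Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid, \emph{Ann. of Math.} 199 (2024).

\bibitem{ADH} F. Ardila, G. Denham and J. Huh, Lagrangian geometry of matroids, \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem{AEP} F. Ardila-Mantilla, C. Eur and R. Penaguiao, The tropical critical points of an affine matroid, \emph{SIAM J. Discrete Math.} 38 (2024).

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, \emph{J. Funct. Anal.} 232 (2006).

\bibitem{Bry} T. Brylawski, A combinatorial model for series-parallel networks, \emph{Trans. Amer. Math. Soc.} 154 (1971).

\bibitem{BO} T. Brylawski and J. Oxley, The Tutte polynomial and its applications, in \emph{Matroid Applications}, Cambridge Univ. Press, 1992.

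\bibitem{Chen} J. Chen, The multiplicative Merino--Welsh inequality for graphs of minimum degree at least three, arXiv:2612.32558.

\bibitem{DFK} M. Dyer, A. Frieze and R. Kannan, A random polynomial-time algorithm for approximating the volume of convex bodies, \emph{J. ACM} 38 (1991).

\bibitem{FG} C. M. da Fonseca and D. D. Goyal, The multiplicative Merino--Welsh conjecture for simple graphs, arXiv:2612.39953.

\bibitem{FS} W. Fulton and B. Sturmfels, Intersection theory on toric varieties, \emph{Topology} 36 (1997).

\bibitem{GJ} L. A. Goldberg and M. Jerrum, Approximating the partition function of the ferromagnetic Potts model, \emph{J. ACM} 59 (2012).

\bibitem{JVW} F. Jaeger, D. L. Vertigan and D. J. A. Welsh, On the computational complexity of the Jones and Tutte polynomials, \emph{Math. Proc. Cambridge Philos. Soc.} 108 (1990).

\bibitem{JS} M. Jerrum and A. Sinclair, Polynomial-time approximation algorithms for the Ising model, \emph{SIAM J. Comput.} 22 (1993).

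\bibitem{Karger} D. R. Karger, A randomized fully polynomial time approximation scheme for the all-terminal network reliability problem, \emph{SIAM J. Comput.} 29 (1999).

\bibitem{LLO} J. Leake, K. Lindberg and S. Oveis Gharan, Optimal trickle-down theorems for path complexes via $\mathcal C$-Lorentzian polynomials with applications to sampling and log-concave sequences, preprint, 2025.

\bibitem{MS} D. Maclagan and B. Sturmfels, \emph{Introduction to Tropical Geometry}, Amer. Math. Soc., 2015.

\bibitem{SvH} Y. Shenfeld and R. van Handel, Mixed volumes and the Bochner method, \emph{Proc. Amer. Math. Soc.} 147 (2019).

\bibitem{Swartz} E. Swartz, Lower bounds for $h$-vectors of $k$-CM, independence, and broken circuit complexes, \emph{SIAM J. Discrete Math.} 18 (2005).

\bibitem{Welsh} D. J. A. Welsh, \emph{Complexity: Knots, Colourings and Counting}, Cambridge Univ. Press, 1993.

\end{thebibliography}

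\end{document}
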